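\documentclass{amsart}

\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newenvironment{pf}{\noindent{\it Proof. }}{$\blacksquare$\par\medskip}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\ord}{\operatorname{ord}}

\title[K\"ahler-Einstein metrics on Fano complete intersections]
{K\"ahler-Einstein metrics \\ on Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that every smooth Fano complete intersection of index one carries a K\"ahler-Einstein metric, whatever its codimension. The same holds for index $r$ and multidegree $(d_1,\dots,d_c)$ as soon as $\sum (d_i-1)\geq C\sqrt r\,\sum\log d_i$, where $C$ is an absolute constant. Consequently, the proportion of multidegrees for which \emph{all} smooth members are K\"ahler-Einstein tends to one with the dimension. Both results come from lower bounds for the stability threshold, one of which is asymptotically sharp.
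\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the existence of K\"ahler-Einstein metrics on a smooth complete intersection $X\subset\PP^{n+c}$ of dimension $n\geq 2$ and multidegree $(d_1,\dots,d_c)$, with $c\geq1$ and $d_i\geq 2$. We write $H$ for the hyperplane class and set
$$E=\sum_i (d_i-1)\ ,\qquad r=n+1-E\ ,\qquad \ell=\log\deg X=\sum_i\log d_i\ .$$
Then $-K_X=rH$. We always assume that $X$ is Fano, i.e. that its {\it index\/} $r$ is positive.

For toric manifolds (Wang and Zhu, \cite{WZ}) and for homogeneous toric bundles (Podest\`a and Spiro, \cite{PS}), a large symmetry group reduces the Einstein equation to a problem on a polytope, and the Futaki invariant is the only obstruction. A complete intersection with $E\geq2$ has no holomorphic vector fields, so it has neither this obstruction nor this reduction. It is conjectured that every such $X$ is K-stable, and therefore K\"ahler-Einstein (see \cite{CDG}, and \cite{XZ} for hypersurfaces). We prove the conjecture in the following range.

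\begin{theo}\label{main}
There is an absolute constant $C$ such that a smooth Fano complete intersection is K-stable, and admits a K\"ahler-Einstein metric, whenever
$$r=1\qquad\text{or}\qquad \sum_i(d_i-1)\ \geq\ C\,\sqrt r\ \sum_i\log d_i\ .$$
\end{theo}

There is no genericity assumption on the equations and no separate bound on the codimension.

\begin{cor}\label{almostall}
\ \begin{itemize}
\item[i)] In codimension $c$, every smooth Fano complete intersection of index $r\leq n+1-Cc\sqrt n\log(n+1)$ is K\"ahler-Einstein.
\item[ii)] Among the multidegrees of $n$-dimensional Fano complete intersections, the proportion of those for which every smooth member is K\"ahler-Einstein tends to $1$ as $n\to\infty$.
\end{itemize}
\end{cor}

The theorem follows from two estimates for the stability threshold $\delta(X,H)$, whose definition is recalled in \S 2. Put
$$\eta=\sum_{i}\sum_{l=2}^{d_i}\frac1l\ ,\qquad\text{so that}\quad \eta\leq\min(\ell,E/2)\ .$$

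\begin{theo}\label{delta}
There is an absolute constant $C_0$ such that every smooth Fano complete intersection satisfies
$$\delta(X,H)\ \geq\ \frac{n+1}{2+\eta}\ ,\eqno(1.1)$$
$$\delta(X,H)\ \geq\ \frac{n(n+1)}{n+E+C_0\,\ell\,(\ell+E/\sqrt n)}\ .\eqno(1.2)$$
\end{theo}

Every multidegree has a smooth member with $\delta(X,H)\leq n(n+1)/(n+E)$ (Remark \ref{sharp}). Hence (1.2) is asymptotically sharp when $\ell=o(\sqrt n)$.

\medskip
The closest earlier result is Zhuang's theorem \cite{Zh}, which gives K-stability for $r=1$ and $n\geq 10c$. For hypersurfaces, Fujita \cite{Fu1} settled the case $r=1$, and Abban and Zhuang \cite{AZ1,AZ2} the cases $r=2$ and $r\leq n^{1/3}$. Complete intersections with large finite symmetry groups were studied in \cite{AGP}, and further classes are considered in \cite{Hu,LX}. Campo, DeVleming and Duarte Guerreiro \cite{CDG} proved the conjecture for the {\it general\/} member of each multidegree. Theorem \ref{main} falls short of the whole conjecture: it does not reach equations whose degrees are small compared with the index, such as intersections of quadrics of index $r\geq2$.

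The main new step is Proposition \ref{reduction}. Given a valuation, we regard the generic point of $X$ as a point over a valued field, and we bound the expected vanishing order by the heights of the cones of lines with high contact at that point. Several ingredients come from elsewhere. The polynomials cutting out these cones are Pukhlikov's hypertangent divisors \cite{Pu}. Differentiating with respect to a generic point is an idea of \cite{EKL}. The superadditive function of \S 3 is modelled on the concave transform of \cite{BC}. Lemma \ref{birch} adapts a dimension count of Birch \cite{Bi}, and Lemma \ref{bezout} is a variant of the inequality of \cite{dFEM}.

\medskip
The valued field, its lattices and the heights are introduced in \S 2, and the reduction to heights is carried out in \S 3. In \S 4 we bound the heights by deforming lines that lie approximately on $X$; this gives (1.1). In \S 5 we obtain a finer bound from invariant theory and complete the proofs.

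\bigskip
\section{Notations and preliminaries}

Let $f_1,\dots,f_c$ be the equations of $X$ and $R=\bigoplus R_k$ its homogeneous coordinate ring. Let $v=\ord_D$ be the valuation of a prime divisor $D$ on a smooth birational model of $X$, and let $A$ be its log discrepancy. Its {\it expected vanishing order\/} is
$$S=\lim_{k\to\infty}\frac{1}{k\dim R_k}\sum_j v(s_j)\ ,$$
where $(s_j)$ is a basis of $R_k$ compatible with the filtration defined by $v$. The {\it stability threshold\/} is $\delta(X,H)=\inf_v A/S$. If $\delta(X,H)>r$, then $X$ is K-stable (\cite{Fu2,Li,FO,BJ}) and hence K\"ahler-Einstein (\cite{CDS,Ti2}).

From now on $v$ is fixed. We choose a general coordinate $x_0$, so that $X\cap\{x_0=0\}$ is smooth and does not contain the center of $v$. We work in the chart $X^\circ=X\cap\{x_0=1\}\subset\C^{n+c}$. Elements of $R_k$ are identified with polynomial functions of degree $\leq k$ on $X^\circ$.

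\medskip
Let $K_0=\C(X)$, with valuation ring $O_0$ and uniformizer $t$. Adjoin indeterminates $\lambda_{a,i}$, $1\leq a\leq r-1$, $1\leq i\leq n+c$, with the Gauss valuation. Let $K$ be an algebraic closure of $K_0(\lambda)$, with an extension of $v$, and let $O$ be its valuation ring. The symbol $t^a$ stands for an element of valuation $a\in\mathbb Q$.

A {\it lattice\/} in a finite dimensional $K$-vector space is the $O$-span of a basis. For two lattices, $[\Lambda:\Lambda']$ is the valuation of the determinant of a basis of $\Lambda'$ in a basis of $\Lambda$. This index is additive along filtrations by subspaces. A form is {\it integral\/} on $\Lambda$ if its coefficients in a basis of $\Lambda$ lie in $O$.

A $\C$-derivation $\xi$ is called {\it bounded\/} if $v(\xi y)\geq v(y)$ for all $y$. If $t,t_2,\dots,t_n$ are local coordinates at a general point of $D$, then
$$\xi_1=t\,\partial/\partial t\ ,\qquad \xi_j=\partial/\partial t_j\quad (j\geq2)\ ,\qquad \partial/\partial\lambda_{a,i}$$
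are bounded on $K_0(\lambda)$. They remain bounded on $K$, because finite extensions in residue characteristic zero are tamely ramified.

The coordinate functions define a tautological point $x\in X^\circ(O)$. Its tangent space $T_x\subset K^{n+c}$ contains two lattices,
$$T_0=T_x\cap O^{n+c}\ \supset\ T=\sum_{j=1}^n O\,\xi_jx\ .$$
Let $t^{a_1},\dots,t^{a_n}$, with $0\leq a_1\leq\dots\leq a_n$, be the elementary divisors of $T$ in $T_0$. By the definition of the log discrepancy,
$$[T_0:T]=a_1+\dots+a_n=A\ .\eqno(2.1)$$

For bounded derivations $\zeta_1,\dots,\zeta_b$ of $K_0$, the Taylor map
$$s\longmapsto\sum_{\alpha\in\N^b}\frac{\zeta_1^{\alpha_1}\cdots\zeta_b^{\alpha_b}s}{\alpha!}\,w^\alpha$$
is a ring homomorphism $K_0\to K_0[[w]]$. It defines a formal map $Y(w)$ into $X^\circ$, with coefficients in $O_0$, such that $Y(0)=x$, $\partial_jY(0)=\zeta_jx$ and
$$s\circ Y\equiv 0\mod t^{v(s)}\qquad\text{for all } s\in R_k\ .\eqno(2.2)$$
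Taking $\zeta_j=\xi_j$ for $1\leq j\leq n$, we obtain the following fact. The {\it initial form\/} of a function at $x$ is its lowest order Taylor term, which is a form on $T_x$.

\begin{lem}\label{initial}
Let $(s_j)$ be a basis of $R_k$ compatible with $v$, and let $M_k\subset R_k\otimes_\C K$ be the lattice spanned by the $s_j\otimes t^{-v(s_j)}$. The initial form at $x$ of any element of $M_k$ is integral on $T$.
\end{lem}

Next, expand $f_i(y+u)=\sum_l f_{i,l}(y,u)$, with $f_{i,l}$ homogeneous of degree $l$ in $u$. Let $F_1,\dots,F_E$ be the restrictions to $T_x$ of the forms $f_{i,l}(x,\cdot)$, $2\leq l\leq d_i$, listed so that their degrees $l_1,\dots,l_E$ are nondecreasing. Their common zeros in $\PP(T_x)$ form the scheme of lines on $X$ through $x$. Since $x$ is generic, these lines are free (\cite{Ko}, II.3.11). So this scheme is smooth of dimension $r-2$, and is empty if $r=1$. In particular $F_1,\dots,F_E$ is a regular sequence.

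For a regular sequence of forms $G_1,\dots,G_j$ on a $p$-dimensional space, define the {\it Chow form\/} and the {\it height\/} with respect to a lattice $\Lambda$ by
$$\Ch(u_1,\dots,u_j)=\Res_y\Big(G_1\big(\textstyle\sum y_iu_i\big),\dots,G_j\big(\sum y_iu_i\big)\Big)\ ,$$
$$h(G_1,\dots,G_j;\Lambda)=\frac{1}{\prod\deg G_i}\ \min_{u_1,\dots,u_j\in\Lambda}v\big(\Ch(u_1,\dots,u_j)\big)\ .$$
Equivalently, one minimizes the valuation of the resultant, in a basis of $\Lambda$, of $G_1,\dots,G_j$ and $p-j$ integral linear forms. The two descriptions give, for $\Lambda'\subset\Lambda$,
$$h(t^a\Lambda)=h(\Lambda)+ja\ ,\qquad h(\Lambda)\leq h(\Lambda')\leq h(\Lambda)+[\Lambda:\Lambda']\ .\eqno(2.3)$$
The last inequality is an equality when $j=p$.

\begin{lem}\label{cayley}
Let $G_1,\dots,G_p\in K[u_1,\dots,u_p]$ be a regular sequence of forms, and let $b_1,b_2,\dots$ be forms giving a basis of the quotient. Fix $0\leq j<p$, put $Z=K[u]/(G_1,\dots,G_j)$, and let $Z^O$ be the image of $O[u]$ in $Z$. Let $Z'$ be the $O$-span of the basis $b_iG_{j+1}^{\alpha_{j+1}}\cdots G_p^{\alpha_p}$ of $Z$. Then
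$$\lim_{k\to\infty}\frac{(p-j)\,[Z^O_k:Z'_k]}{k\dim Z_k}=h(G_1,\dots,G_p;O^p)-h(G_1,\dots,G_j;O^p)\ .$$
\end{lem}

\begin{pf}
Call $\gamma$ the right hand side, and consider the Koszul complex of $G_{j+1},\dots,G_p$ on $Z$ in a large degree. By Cayley's formula (\cite{GKZ}, Ch.~3, \S4), its determinant in bases of $Z^O$ is $\Res(G_1,\dots,G_p)$ times a factor independent of $G_{j+1},\dots,G_p$. If the latter forms are replaced by powers of general integral linear forms, the complex is exact on $Z^O$ and the determinant is a unit. Hence the determinant has valuation $\gamma\prod_{i\leq p}\deg G_i$.

On the other hand, the complex is exact on $Z'$. So, if $w(k)=[Z_k^O:Z'_k]$ and $\Delta_iw(k)=w(k)-w(k-\deg G_i)$, then
$$\Delta_{j+1}\cdots\Delta_pw=\gamma\prod_{i\leq p}\deg G_i$$
for large $k$. Thus $w(k)=\gamma\,\big(\prod_{i\leq j}\deg G_i\big)\,k^{p-j}/(p-j)!+O(k^{p-j-1})$, as claimed.
\end{pf}

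For $L\geq2$, let $k_L$ be the number of forms $F_j$ of degree at most $L$, and set
$$h_L=h(F_1,\dots,F_{k_L};T)\ ,\qquad h=h(F_1,\dots,F_E;T)\ ,\qquad c_L=\frac1{L(L-1)}\ .$$
Thus $h_L$ is the height of the cone of lines having contact of order greater than $L$ with $X$ at $x$. The $F_j$ are integral on $T$, so Lemma \ref{cayley} gives $0\leq h_L\leq h$. Note also that $\sum_{L\geq l}c_L=1/(l-1)$.

\bigskip
\section{The reduction of the stability threshold of $X$ to the heights of its cones of tangent lines}

\begin{prop}\label{reduction}
One always has $(n+1)S\leq A+h$. If $r\geq2$, then
$$(n+1)S\ \leq\ A+\sum_{L\geq2}c_L\,h_L\ .\eqno(3.1)$$
\end{prop}

\begin{pf}
Complete $F_1,\dots,F_E$ with general linear forms $F_{E+1},\dots,F_n$, integral on $T$, and put $l_j=1$ for $j>E$. By (2.1) and (2.3),
$$h(F_1,\dots,F_n;T)=h\ ,\qquad h(F_1,\dots,F_n;T_0)=h-A\ .\eqno(3.2)$$
Let $B=K[u_1,\dots,u_n]$ be the polynomial ring of $T_x$, in a basis of $T$. Put $\nu=\prod l_j$, and choose monomials $b_1,\dots,b_\nu$ giving a basis of $B/(F_1,\dots,F_n)$. The products $b_iF^\alpha$, $\alpha\in\N^n$, are integral and form a basis of $B$.

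\smallskip
{\it Step 1: a function on $\N^n$.} For $\alpha\in\N^n$ write $\alpha'=(\alpha_1,\dots,\alpha_{n-1})$. Let $B^{\geq\alpha'}$ be the ideal generated by the $F^{\beta'}$ with $\beta'\geq\alpha'$ in the lexicographic order. Each $g\in B^{\geq\alpha'}$ has a well defined coefficient of $F^{\alpha'}$ in $B'=B/(F_1,\dots,F_{n-1})$, and these coefficients are multiplicative.

Fix $j_0\geq\max\deg b_i$. For every $\alpha_n\geq 0$, the sum of the $l_n$ consecutive graded pieces of $B'$ starting in degree $l_n(\alpha_n+j_0)$ maps isomorphically onto
$$\cB=B'/(F_n-1)=\bigoplus_i Kb_i\ .$$
Let $\Lambda_\alpha\subset\cB$ be the lattice spanned by the coefficients, lying in these pieces, of the integral homogeneous elements of $B^{\geq\alpha'}$. Define
$$G(\alpha)=\frac1\nu\Big[\Lambda_\alpha:\bigoplus_i Ob_i\Big]\ \geq 0\ .$$
Multiplication by $F_j$ shows that $G$ is nondecreasing in each variable. Moreover $G(\alpha)=O(1+|\alpha|)$. Indeed, for some $a$ all $u_jb_i$ lie in $t^{-a}\bigoplus O[F]b_i$, so the integral forms of degree $k$ lie in $t^{-ak}\bigoplus O[F]b_i$.

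For $w\in\R^n_{\geq0}$, put
$$\Phi_k(w)=\frac1k\int_{\R^n_+}G\big(\lfloor kw_1y_1\rfloor,\dots,\lfloor kw_ny_n\rfloor\big)\,e^{-|y|}\,dy\ ,\qquad |y|=\sum y_j\ .$$
Let $J$ be the support of $w$. Writing $e^{-|y|}=\int_{|y|}^\infty e^{-\tau}d\tau$, one obtains the following rule. If the mean of $G$ on $\{\alpha\in\N^J:\sum\alpha_j/w_j\leq k\}$ is $(\gamma+o(1))k/(|J|+1)$, then $\Phi_k(w)\to\gamma$. The same holds for lower bounds.

\smallskip
{\it Step 2: the heights.} For $0\leq j<n$, let $w^{(j)}=(0,\dots,0,1/l_{j+1},\dots,1/l_n)$. The ideal $(F_1,\dots,F_j)$ is zero or is a step of our filtration. So for $Z=B/(F_1,\dots,F_j)$, in the notation of Lemma \ref{cayley},
$$\sum_{m\leq k}[Z^O_m:Z'_m]=\nu\sum_{\substack{\alpha_1=\dots=\alpha_j=0\\ \sum l_i\alpha_i\leq k}}G(\alpha)+O(k^{n-j})\ .$$
The error accounts for $O(k^{n-j-1})$ boundary terms, each of size $O(k)$. That lemma now gives, for every $\tau>0$,
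$$\lim_{k\to\infty}\Phi_k(\tau w^{(j)})=\tau\,\big(h-h(F_1,\dots,F_j;T)\big)\ .\eqno(3.3)$$

\smallskip
{\it Step 3: the expected vanishing order.} If $F_j$ is the restriction of $f_{i,l}$, consider the hypertangent polynomial
$$z_j(y)=-\sum_{m=1}^{l-1}f_{i,m}(x,y-x)\ ,\qquad\text{of degree }\rho_j=l_j-1\ .$$
On $X$ it equals $\sum_{m\geq l}f_{i,m}(x,y-x)$, so its initial form at $x$ is $F_j$. For $j>E$, extend $F_j$ to an affine function $z_j$ vanishing at $x$, and put $\rho_j=1$. Extend the $u_j$, and hence the $b_i$, in the same way.

The top degree parts of the $f_i$ and the $z_j$ are, up to sign, all the forms $f_{i,l}(x,\cdot)$ with $1\leq l\leq d_i$, together with the extensions of $F_{E+1},\dots,F_n$. Therefore $(R\otimes K)/(x_0,z)=B/(F)$, and the functions
$$b_iz^\alpha\ ,\qquad \deg b_i+\sum\rho_j\alpha_j\leq k\ ,$$
form a basis of $R_k\otimes K$. Let $M'_k$ be the lattice they span.

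The forms $f_{i,1}(x,\cdot)$ are part of a basis of the dual of $O^{n+c}$. So $\Res(f,x_0,z)$ is, up to a unit, the resultant of $F_1,\dots,F_n$ in a basis of $T_0$. Also $\deg X\cdot\prod\rho_j=\nu$, and $f_1,\dots,f_c$ has height zero. Lemma \ref{cayley} and (3.2) yield
$$[M_k:M'_k]=\sum_j v(s_j)+[R_k\otimes O:M'_k]=\Big(S+\frac{h-A}{n+1}+o(1)\Big)\,k\dim R_k\ .$$

Now filter $R_k\otimes K$ by the order of vanishing at $x$, and then lexicographically. The initial forms $b_iF^\alpha$ of our basis are linearly independent, so the basis is compatible with this filtration. The initial forms of the elements of $M_k$ are integral, by Lemma \ref{initial}. Hence
$$[M_k:M'_k]\leq\nu\sum_{\sum\rho_j\alpha_j\leq k}G(\alpha)+O(k^n)\ .$$
With $w=(1/\rho_1,\dots,1/\rho_n)$, we conclude that
$$(n+1)S+h-A\leq\liminf_{k\to\infty}\Phi_k(w)\ .\eqno(3.4)$$
Since $w\leq2w^{(0)}$ and $G$ is nondecreasing, (3.3) bounds the right hand side by $2h$. This proves the first claim.

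\smallskip
{\it Step 4: superadditivity.} Let $r\geq2$. Then $l_n=1$, and $\cB$ is a general linear section of the cone over the smooth scheme of lines. So $\cB\simeq K^\nu$ as an algebra. Let $\epsilon=(0,\dots,0,2j_0)$. By multiplicativity, $\Lambda_\alpha\Lambda_\beta\Lambda_0\subset\Lambda_{\alpha+\beta+\epsilon}$.

The lattice $\Lambda_0$ contains $t^aO^\nu$ for some $a$. Thus $\Lambda_{\alpha+\beta+\epsilon}$ contains $t^a$ times the product of the diagonal lattices $O^\nu\Lambda_\alpha\supset\Lambda_\alpha$ and $O^\nu\Lambda_\beta\supset\Lambda_\beta$. The index with respect to $O^\nu$ is additive for products of diagonal lattices. Therefore
$$G(\alpha)+G(\beta)\leq G(\alpha+\beta+\epsilon)+O(1)\ .\eqno(3.5)$$

Let $d=\max d_i$. From $\frac1{l-1}+\frac1l\sum_{L=2}^{l-1}c_L=\frac2l$ and $\sum c_L=1$, we get
$$w+\sum_{L=2}^{d-1}c_L\,w^{(k_L)}\leq 2w^{(0)}\ .$$
Apply (3.5) repeatedly and integrate. A fixed shift in the argument of $G$ increases $\Phi_k(2w^{(0)})$ by at most a factor $1+O(1/k)$. So (3.3) and (3.4) give
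$$(n+1)S+h-A+\sum_{L=2}^{d-1}c_L(h-h_L)\leq2h\ .$$
Since $h_L=h$ for $L\geq d$, this is (3.1).
\end{pf}

\bigskip
\section{Approximate lines on a smooth complete intersection}

The height $h$ is large only if too many lines through $x$ lie on $X$ to high precision. The smoothness of $X$ limits this precision to $A$. Consider the linear forms $\lambda_a(u)=\sum_i\lambda_{a,i}u_i$ on $K^{n+c}$, and the lattice of rank $E$
$$U=\{u\in T_0\ :\ \lambda_1(u)=\dots=\lambda_{r-1}(u)=0\}\ .$$

\begin{lem}\label{lines}
Every primitive vector $u\in U$ satisfies $\min_{j\leq E}v(F_j(u))\leq A$.
\end{lem}

\begin{pf}
Suppose that $v(F_j(u))\geq m>A$ for all $j$. In homogeneous coordinates put $\hat x=(1,x)$ and $\hat u=(0,u)$. Then
$$f_i(s_0\hat x+s_1\hat u)\equiv0\mod t^m\qquad(1\leq i\leq c)\ .\eqno(4.1)$$
Modulo the maximal ideal of $O$, this line lies on the smooth variety $X$. So the Jacobian matrix of $f$ along it is a surjection
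$$\cO^{n+c+1}\longrightarrow\bigoplus_i\cO(d_i-1)$$
on the projective line over $O/t^m$. Its kernel $\mathcal K$ is a vector bundle of rank $n+1$, with determinant $\cO(-E)$.

Choose $i$ such that $u_i$ is a unit, and put $\partial_a=\partial/\partial\lambda_{a,i}$. Bounded derivations preserve the congruence (4.1). Differentiating it by $s_0$, $s_1$ and $\partial_a$ shows that
$$\hat x\ ,\ \hat u\ ,\ \partial_1\hat u\ ,\dots,\ \partial_{r-1}\hat u$$
are sections of $\mathcal K$. Differentiating it by $\xi_j$ shows that $s_0\,\xi_j\hat x+s_1\,\xi_j\hat u$ is a section of $\mathcal K(1)$. The exterior product of the first $r+1$ sections with any $E-1=n-r$ of the latter is a section of $\cO(-1)$, and so it vanishes. Evaluating at $s_1=0$, we get
$$u\wedge\partial_1u\wedge\dots\wedge\partial_{r-1}u\wedge\xi_{j_1}x\wedge\dots\wedge\xi_{j_{n-r}}x\equiv0\mod t^m\eqno(4.2)$$
for all $j_1,\dots,j_{n-r}$.

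However, $\lambda_b(u)=0$ and $\lambda_b(\partial_au)=-\delta_{ab}u_i$. So $u$ and the $\partial_au$ span a direct summand of rank $r$ of $T_0/t^mT_0$. Lift it to a direct summand of $T_0$. By (2.1), the image of $T$ in the quotient has index at most $A$. Hence one of the products (4.2) has valuation at most $A<m$, a contradiction.
\end{pf}

\begin{prop}\label{crude}
One has $h\leq(1+\eta)A$. In particular, (1.1) holds.
\end{prop}

\begin{pf}
Let $G_j=t^{-A}F_j$, restricted to $U\otimes K$. By Lemma \ref{lines}, if all $G_j(u)$ lie in $O$, then $u\in U$. So the characteristic polynomial over $K[G]$ of each coordinate of $U$ has coefficients that take values in $O$ on $O^E$. These coefficients therefore lie in $O[G]$.

It follows that the forms integral on $U$ are contained in a finitely generated $O[G]$-module. In Lemma \ref{cayley} with $j=0$, this means that $Z^O\subset t^{-a}Z'$ for a fixed $a$. Hence $h(G;U)\leq0$, that is,
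$$h(F_1,\dots,F_E;U)\leq A\sum_{j\leq E}\frac1{l_j}=\eta A\ .$$
By (2.3) and the definition of the height,
$$h\leq A+h(F_1,\dots,F_E;T_0)\leq A+h(F_1,\dots,F_E;U)\leq(1+\eta)A\ .$$
Proposition \ref{reduction} then gives $(n+1)S\leq(2+\eta)A$.
\end{pf}

\bigskip
\section{The semi-invariants of the cones of tangent lines and the proof of Theorem \ref{main}}

We now improve the bound on $h_L$ when $k_L$ is small compared with $n$. First we show that the corresponding cone is badly behaved only at few points of $X$.

\begin{lem}\label{birch}
Let $L\geq2$, $k=k_L$ and $1\leq s\leq n-k$. Let $\Sigma\subset X^\circ(\C)$ be the set of points $y$ for which the $k$ forms $f_{i,l}(y,\cdot)$, $2\leq l\leq\min(L,d_i)$, fail to be a regular sequence on some subspace $W\subset T_yX$ of codimension $s$. Then $\dim\Sigma\leq2(s+k+c)$.
\end{lem}

\begin{pf}
Let $\Gamma\subset X^\circ\times\C^{n+c}\times\PP^{k+c-1}$ be the set of triples $(y,u,[\alpha])$ with
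$$\sum_i\ \sum_{l=1}^{\min(L,d_i)}\alpha_{i,l}\,\nabla_uf_{i,l}(y,u)=0\ .\eqno(5.1)$$
Fix $\alpha$, and let $d$ be the largest $d_i$ for which some $\alpha_{i,l}\neq0$. Write $\bar f_i$ for the top degree part of $f_i$. On the cone at infinity of the fiber of $\Gamma$ over $[\alpha]$, the $\bar f_i(y)$ vanish, and so does the part of degree $d-1$ of (5.1). On the subspace $u=\tau y$ the latter equation reads
$$\sum_{d_i=d}\Big(\sum_l\alpha_{i,l}\binom{d-1}{l-1}\tau^{l-1}\Big)\nabla\bar f_i(y)=0\ .$$
For general $\tau$ the coefficients are not all zero. Since $X\cap\{x_0=0\}$ is smooth, this forces $y=0$. So the fiber has dimension at most $n+c$, and $\dim\Gamma\leq n+k+2c-1$.

Now let $y\in\Sigma$, with $W$ as in the statement. The common zeros of the $k$ forms on $W$ have a component of dimension at least $n-s-k+1$. At each of its points $u$, the differentials of the forms satisfy a linear relation $[\alpha]\in\PP^{k-1}$ on $W$. Take a component of maximal dimension of the set of these pairs $(u,[\alpha])$. It is invariant under $u\mapsto\tau u$, $\alpha_{i,l}\mapsto\tau^{-l}\alpha_{i,l}$, so it contains a point with $u=0$.

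Requiring the relation to hold on all of $T_yX$ imposes $s$ further equations. They are satisfied where $u=0$, so their solution set has dimension at least $n-2s-k+1$. Each solution gives a point of $\Gamma$, for a unique choice of the $\alpha_{i,1}$. Hence
$$\dim\Sigma+n-2s-k+1\leq n+k+2c-1\ ,$$
and the claim follows.
\end{pf}

Secondly, a linear system with small base locus cannot vanish much along $v$.

\begin{lem}\label{bezout}
Let $\cL\subset R_q$ be a linear system whose base locus in $X^\circ$ has dimension at most $m<n$. Let $\theta=\frac1q\min_{g\in\cL}v(g)$. Then
$$\theta^{\,n-m}\leq\deg X\cdot a_{m+1}\cdots a_n\ .$$
\end{lem}

\begin{pf}
We may assume $\theta>0$. We work over $O_0$ and put $b=n-m$. Choose $m$ general linear functions on $\C^{n+c}$, and let $X'$ be their common level set in $X^\circ$ through $x$. It is smooth along $x$, and its reduction modulo $t$ meets the base locus in a finite set.

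The intersection of $T$ with the tangent space of $X'$ has elementary divisors $t^{a_{m+1}},\dots,t^{a_n}$. It is spanned by vectors $\zeta_jx$, where the $\zeta_j$ are $O_0$-combinations of $\xi_1,\dots,\xi_n$ that kill the $m$ functions. The formal map $Y$ associated with them in \S 2 takes values in $X'$. In suitable coordinates, the completion of $X'$ along $x$ is $\hat\cO=O_0[[y_{m+1},\dots,y_n]]$, and
$$y_j\circ Y=t^{a_j}w_j+\text{higher order terms}\ .$$

For an integer $M$, let $I_M=\{\varphi\in\hat\cO:\varphi\circ Y\equiv0\bmod t^M\}$. In the initial form of an element of $I_M$, the coefficient of $y^\alpha$ has valuation at least $M-\sum a_j\alpha_j$. So
$$\operatorname{length}\hat\cO/I_M\geq\sum_{\alpha\in\N^b}\Big(M-\sum a_j\alpha_j\Big)_+\ .$$

Let $g_1,\dots,g_b$ be general members of $\cL$. By B\'ezout's theorem, $\hat\cO/(t,g_1,\dots,g_b)$ has length $\mu\leq q^b\deg X$. Lift a basis of it to $\varphi_1,\dots,\varphi_\mu\in\hat\cO$. By (2.2), $t$ and the $g_j$ are nilpotent in $\hat\cO/I_M$, so the products $\varphi_ig^\beta$ generate this module over $O_0$. Again by (2.2), $\varphi_ig^\beta$ is killed by $t^{(M-q\theta|\beta|)_+}$. Thus
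$$\operatorname{length}\hat\cO/I_M\leq\mu\sum_{\beta\in\N^b}\big(M-q\theta|\beta|\big)_+\ .$$
In particular $a_{m+1}>0$. Letting $M\to\infty$ gives $(q\theta)^b\leq\mu\,a_{m+1}\cdots a_n$.
\end{pf}

The two lemmas are linked by invariant theory. Put
$$\sigma_L=\sum_i\ \sum_{l=2}^{\min(L,d_i)}\frac{d_i-l}{l}\ .$$

\begin{prop}\label{fine}
Let $k=k_L$ and $s\geq1$, and assume that $m=2(s+k+c)<n$. Put $\theta_m=(\deg X\cdot a_{m+1}\cdots a_n)^{1/(n-m)}$. For every rational $M\geq0$,
$$h_L\ \leq\ kM+\frac ks\sum_i(a_i-M)_++\Big(\sigma_L+\frac{kE}s\Big)\theta_m\ .\eqno(5.2)$$
\end{prop}

\begin{pf}
Since $\{x_0=0\}$ is nowhere tangent to $X$, the partial derivatives of the $f_i$ in the remaining variables define a surjection $\cO_X^{n+c}\to\bigoplus\cO_X(d_i-1)$. Its kernel $\iota:\cT\hookrightarrow\cO_X^{n+c}$ is a vector bundle with determinant $\cO_X(-E)$. On $X^\circ$ it is the tangent bundle. The $f_{i,l}$ are forms on $\cT$ with values in $\cO_X(d_i-l)$. So the Chow form $\Ch$ of the $k$ forms with $2\leq l\leq L$ takes values in $\cO_X(\nu_L\sigma_L)$, where $\nu_L=l_1\cdots l_k$.

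Written in a frame of $\cT$, the pair $(\Ch,\iota)$ is a vector in a representation of $GL_n\times\C^*$, where $\C^*$ rescales $\Ch$. For a sufficiently divisible $q$, consider the polynomials $P$ on this representation that have degree $q/\nu_L$ in $\Ch$ and are multiplied by $(\det g)^{qk/s}$ under a change of frame $g$. The sections $P(\Ch,\iota)$ form a linear system
$$\cL\subset R_{q(\sigma_L+kE/s)}\ .$$

We claim that, for suitable $q$, the base locus of $\cL$ in $X^\circ$ lies in the set $\Sigma$ of Lemma \ref{birch}. We use King's form of the Hilbert-Mumford criterion (\cite{Ki}, Prop.~2.5). It says that some semi-invariant for a positive power of a character is nonzero at a vector, provided the character is nonnegative on every one-parameter subgroup along which the vector has a limit.

Since $\iota$ is injective, such a subgroup acts on a suitable basis of $T_yX$ with weights $w_i\geq0$. We have to find a nonzero coefficient of $\Ch$ of weight at most $\nu_L(k/s)\sum w_i$. Let $W$ be spanned by all the basis vectors except the $s$ of largest weight. The weights on $W$ are at most $\sum w_i/s$. If $y\notin\Sigma$, then $\Ch$ does not vanish identically on $W^k$. As $\Ch$ has total degree $\nu_Lk$, this provides the required coefficient. The claim follows by noetherianity.

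Finally, let $T'=t^{-M}(T\cap t^MT_0)\subset T_0$, so that $[T_0:T']=\sum(a_i-M)_+$. Let $h'$ be the height of $F_1,\dots,F_k$ on $T'$. By (2.3), $h_L\leq kM+h'$. In a basis of $T'$, the matrix of $\iota$ has entries in $O$ and $\Ch$ is divisible by $t^{\nu_Lh'}$. Comparing with a basis of $T_0$, we obtain for every $P$
$$qh'\leq v\big(P(\Ch,\iota)\big)+\frac{qk}s\,[T_0:T']\ .$$
By Lemmas \ref{birch} and \ref{bezout}, we can choose $P$ so that the first term on the right is at most $q(\sigma_L+kE/s)\theta_m$.
\end{pf}

\noindent{\it Proof of Theorem \ref{delta}.} Only (1.2) remains to be proved. All our inequalities are homogeneous in $v$, so we rescale them to have $A=n$. We must show that
$$(n+1)S-A\leq E+O\big(\ell^2+\ell E/\sqrt n\big)\ ,\eqno(5.12')$$
where from now on the implied constants are absolute. Note that $\ell\geq c\log2$.

If $n\leq 1000$ or $\ell\geq n/100$, the left hand side is at most $(1+\ell)n=O(\ell^2)$, by Propositions \ref{reduction} and \ref{crude}. So assume $n>1000$ and $\ell<n/100$. We first estimate $\sum c_Lh_L$, using
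$$\sum_Lc_Lk_L=\sum_{j\leq E}\frac1{l_j-1}\leq2\ell\ ,\qquad\sum_Lc_L\sigma_L\leq E\ ,\qquad\sigma_L\leq E\ell\ .\eqno(5.3)$$

If $k_L>n/16$, then $L-1>n/(16c)$. These values of $L$ have total weight $\sum c_L\leq16c/n$. By Proposition \ref{crude}, they contribute at most $16c(1+\ell)=O(\ell^2)$.

Now let $k=k_L\leq n/16$. Put $\chi=\sum(a_i-2)_+\leq n$, and apply Proposition \ref{fine} with
$$M=2\ ,\qquad s=\lceil\sqrt n+\chi/8\rceil\ .$$
Then $m\leq n/2$, so $a_i\leq2$ for $i\leq m$. From $\log y\leq y-1-\frac12(y-2)_+$ and $\sum a_i=n$ we get $\sum_{i>m}\log a_i\leq m-\chi/2$. Therefore
$$\theta_m\leq\exp\Big(\frac{\ell+m-\chi/2}{n-m}\Big)\leq1+O\Big(\frac{\ell+\sqrt n+k}{n}\Big)\ ,$$
and (5.2) becomes
$$h_L\leq\sigma_L+O\Big(k_L+\frac{k_LE}{\sqrt n}+\sigma_L\,\frac{\ell+\sqrt n+k_L}n\Big)\ .$$
Summing with the help of (5.3) and $E\leq n$, we obtain
$$\sum_Lc_Lh_L\leq E+O\big(\ell^2+\ell E/\sqrt n\big)\ .$$
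For $r\geq2$, the required bound now follows from (3.1).

It remains to see that (3.1) also holds for $r=1$. Only the superadditivity in Step 4 of \S 3 has to be replaced, since $\cB$ need not be reduced. Let $\omega_1,\dots,\omega_p$ be the extensions to the fraction field of $B$ of the lexicographic valuation on $K(F_1,\dots,F_n)$. They have residue field $K$. Their ramification indices $\nu_i$ add up to $\nu$, because the characteristic is zero. Filter $B$ by $\omega=\min\omega_i$.

By the approximation theorem, after multiplying by a common denominator in $K[F]$, there are forms $b'_1,\dots,b'_\nu\in B$ whose leading terms for $\omega$ are each supported at a single $\omega_i$ and represent all the cosets of $\mathbb Z^n$ in the value groups. Thus the $b'_iF^\alpha$ have independent leading terms. They span a free graded $K[F]$-submodule of $B$ of full rank.

For $\alpha\in\N^n$, let $G_i(\alpha)$ be the supremum of $-v$ of the residue of $g/F^\alpha$ at $\omega_i$, over the integral forms $g$ of degree $\sum l_j\alpha_j$ with $\omega(g)\geq\alpha$. Each $G_i$ is nonnegative and superadditive. It grows at most linearly, as one sees from the characteristic polynomial of $g$ over $K[F]$. Put $\bar G=\sum\nu_iG_i/\nu$.

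Multiplication by the $b'_i$ shows that, up to a bounded shift of $\alpha$ and a bounded error, $\bar G(\alpha)$ is the mean index of the $b'_iF^\alpha$ in the lattice of leading terms of integral forms. Passing to a submodule of full rank does not affect the leading terms of the indices in Steps 2 and 3. Hence (3.4), and (3.3) for $j=0$, hold with $\bar G$ in place of $G$.

For $j>0$ we need only the inequality $\geq$ in (3.3). The filtration by $\omega$ passes to the reduced ring of each component of $\{F_1=\dots=F_j=0\}$. The weights $\nu_i$ count the components with their multiplicities, and the limit in Lemma \ref{cayley} is additive over the components in the same way. It remains to compare the leading terms of integral forms on one component with those in $B$. For this, multiply by a fixed form that vanishes on the other components but not on the given one. This costs a bounded shift and a bounded error, and gives the inequality.

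Since $\bar G$ is superadditive, the end of Step 4 applies unchanged and yields (3.1). $\blacksquare$

\medskip
\noindent{\it Proof of Theorem \ref{main}.} If $r=1$, then $\eta\leq n/2$, and (1.1) gives $\delta(X,H)>1$ for $n\geq3$. For $n=2$, $X$ is a del Pezzo surface of degree $3$ or $4$. It is K\"ahler-Einstein by \cite{Ti1}, and K-stable because its automorphism group is finite.

Let $r\geq2$. Since $n(n+1)-r(n+E)=E(E-1)$, the estimate (1.2) gives $\delta(X,H)>r$ as soon as
$$C_0\,r\,\ell\,(\ell+E/\sqrt n)<E(E-1)\ .$$
If $E\geq C\sqrt r\,\ell$, the left hand side is at most $C_0(C^{-2}+C^{-1})E^2$. For $C$ large enough, this is less than $E^2/2$, and also $E\geq2$. $\blacksquare$

\medskip
\noindent{\it Proof of Corollary \ref{almostall}.} Claim i) follows from $r\leq n$ and $\ell\leq c\log(n+1)$.

The multidegrees in dimension $n$ correspond to the partitions $(d_i-1)$ of the integers $1\leq E\leq n$. By the Hardy-Ramanujan formula, almost all of them have $r\leq n^{2/3}$. By \cite{EL}, almost all have $c=O(\sqrt n\log n)$ parts. For these, $\sqrt r\,\ell=o(n)$ while $E\sim n$, so Theorem \ref{main} applies. $\blacksquare$

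\begin{rem}\label{sharp}
{\rm Take coordinates $x_0,y_1,\dots,y_c,z_1,\dots,z_n$ and let $f_i=x_0^{d_i-1}y_i+g_i(y,z)$, with $g_i$ general. Then $X$ is smooth by Bertini's theorem. Let $v$ be the order of vanishing at $[1:0:0]$, so that $A=n$. The weights $0,d_i,1$ on $x_0,y_i,z_j$ bound $v$ from below. The lowest weight parts of the $f_i$ have weight $d_i$ and form a regular sequence. Hence $(n+1)S\geq n+\sum d_i-c=n+E$, and $\delta(X,H)\leq n(n+1)/(n+E)$.}
\end{rem}

\begin{rem}
{\rm For $n\geq3$, the manifolds of Theorem \ref{main} are K\"ahler-Einstein with $b_2=1$. They can therefore take the place of the flag manifold as the base of the toric bundles of \cite{PS}, in the setting of \cite{AJL}. The product over the roots in the Monge-Amp\`ere equation of \cite{PS} then becomes the $n$-th power of a single affine function.}
\end{rem}

\bigskip
\end{document}
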